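# Seifert fibered 1/q surgeries with |q| ≥ 3 occur only on torus knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ozsváth and Szabó showed that if 1/q surgery on a knot in S³ is Seifert fibered, then the non-zero torsion coefficients of the knot have the same sign. We prove that for |q| ≥ 3 such a knot, if non-trivial, is a torus knot. This was known for |q| ≥ 9. More generally, the non-integral Seifert fibered slopes of a hyperbolic knot all have the form n ± 1/q for a single non-zero integer n.

## 1. Introduction

### Previous results

Let $K\subset S^3$ be a knot with torsion coefficients $t_i(K)$. Ozsváth and Szabó [OS] proved that if $S^3_{1/q}(K)$ is Seifert fibered, then the non-zero $t_i(K)$ have the same sign. Z. Wu [WuZ] and Gainullin [Gai] extended this to other slopes, in particular to all Seifert fibered surgeries with $|H_1|\le 3$.

Conjecturally, only torus knots and their cables have non-integral Seifert fibered surgeries (see [Mc]). For hyperbolic knots, the best general results on Seifert fibered slopes $p/q$ that I know of are these.

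* Lackenby and Meyerhoff [LM] proved $|q|\le 8$.
* The Gabai–Mosher laminations, with work of Brittenham [Br] and Y.-Q. Wu [WuY], put $p/q$ within distance 2 of a degeneracy slope. That slope is $\infty$ or an integer of absolute value at most $4g(K)-2$ [Ga2]. Ichihara [Ic] deduced that $|q|\le2$ or $|p/q|\le 4g(K)$. These statements allow the degeneracy slope 0, so they exclude no slope $1/q$.
* For fibered knots the degeneracy slope is not $0$ or $\pm1$, which excludes $1/q$ for $|q|\ge3$ (see [Ni]).

### New results

**Theorem A.** *Let $K\subset S^3$ be a non-trivial knot and let $|q|\ge3$. Then $S^3_{1/q}(K)$ is Seifert fibered if and only if $K$ is a torus knot. The same holds for every slope $r$ with $0<|r|<2/3$ and $|r|\ne1/2$.*

For $|q|\geq 3$ this replaces the sign obstruction of [OS] by a classification.

**Theorem B.** *Let $K\subset S^3$ be hyperbolic. There is an integer $n\neq0$ such that every non-integral Seifert fibered slope $p/q$ of $K$ satisfies $|p-nq|=1$.*

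Theorem B lowers the distance from 2 to 1 and rules out $n=0$.

**Corollary.** *Let $r$ be a slope as in Theorem A.*

1. *$r$-surgery on every hyperbolic knot is hyperbolic.*
2. *$r$ is a characterizing slope for every non-trivial torus knot.*

In this range of slopes, (2) was known for denominators at least 9 [Mc].

These results follow from a statement about groups. Let $X$ be the exterior of $K$, and let $P=H_1(\partial X)$, with meridian $\mu$ and longitude $\lambda$.

**Theorem C.** *Let $K$ be hyperbolic. There is a homomorphism $c:P\to\mathbb R$ with $c(\lambda)=1$ and the following property. If $\alpha\in P$ is primitive, $c(\alpha)\ne0$, and $c(\alpha)$ does not generate $c(P)$, then $\pi_1(X(\alpha))$ is infinite and has trivial centre.*

The slopes $\pm1$ cannot be added to Theorem A, as the figure-eight knot shows. I do not settle the slopes $\pm1/2$. The proofs show that a counterexample there must be hyperbolic with $n=\pm1$.

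### Sources of the method

The map $c$ plays the role of the degeneracy locus of Gabai and Oertel [GO]. We construct it directly from Gabai's foliation [Ga1] and do not use the Gabai–Mosher theorem. The transport in §4 is an order-theoretic version of Thurston's leftmost sections, developed by Calegari and Dunfield [CD]. Extracting tree-like structure from such sections is modelled on Calegari's laminations [Ca]. Lemma 2 concerns Bowditch's pretrees [Bo]. Lemma 3 is analogous to the Greendlinger lemma for rotating families [DGO], and its proof is a combinatorial index count in the spirit of [GO].

## 2. Angle systems

In §§2–4 the knot $K$ is hyperbolic. Let $G=\pi_1X$. Let $\mathcal C$ be the set of boundary planes of the universal cover $\tilde X$; we call them *cusps*. The group $G$ acts transitively on $\mathcal C$. The stabilizer $P_x$ of a cusp $x$ is canonically isomorphic to $P$, and we write $\beta_x\in P_x$ for the element corresponding to $\beta\in P$. By hyperbolicity, a non-trivial element of $P_x$ fixes no other cusp.

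An *angle system* consists of a homomorphism $c:P\to\mathbb R$ with $c(\lambda)=1$, and functions $f_x:\mathcal C\setminus\{x\}\to\mathbb R$, each defined up to an additive constant. Put
$$\theta_x(y,z)=f_x(z)-f_x(y),\qquad \varepsilon=\inf\big(c(P)\cap(0,\infty)\big).$$
We require three axioms.

* **(A1)** $\theta_{gx}(gy,gz)=\theta_x(y,z)$ for $g\in G$, and $\theta_x(y,\beta_xy)=c(\beta)$ for $\beta\in P$.
* **(A2)** For distinct $x,y,z$, either $\theta_x(y,z)=0$ or $\theta_y(x,z)=0$.
* **(A3)** For all $y,z$ and all $\eta>\varepsilon$, only finitely many $x$ have $|\theta_x(y,z)|\ge\eta$.

**Proposition 1.** *Every hyperbolic knot in $S^3$ has an angle system.*

This is proved in §4. We say that $x$ lies *between* $y$ and $z$ if $x\ne y,z$ and $\theta_x(y,z)\ne0$.

**Lemma 2.** *Assume (A2). Every finite set $W\subset\mathcal C$ embeds in a finite tree so that betweenness in $W$ is betweenness in the tree.*

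*Proof.* Induct on $|W|$. If no point lies between two others, take $W$ to be the leaves of a star. Otherwise some $f_x$ has level sets $W_1,\dots,W_k$ on $W\setminus\{x\}$, with $k\ge2$. Take trees for the sets $W_i\cup\{x\}$ and join them at $x$.

Betweenness at $x$ is then correct. For $v\in W_i$ and $z\in W_j$ with $j\ne i$, (A2) gives $f_v(z)=f_v(x)$. So betweenness at $v$ is correct too. ∎

Three cusps thus span a tripod, possibly degenerate. In particular, for given $y,w,z$, at most one cusp $x$ has $f_x(y),f_x(w),f_x(z)$ all different.

## 3. Proof of Theorem C

Fix an angle system and let $\alpha$ be as in Theorem C. The hypothesis says that $\kappa:=|c(\alpha)|>\varepsilon$. Call a power of $\alpha_v$ a *rotation about $v$*. The rotations generate a normal subgroup $N$, and $\Gamma=G/N$ is $\pi_1(X(\alpha))$.

Define the set of *fold points*
$$F(y,z)=\{v\neq y,z:\ \theta_v(y,z)\in\kappa\mathbb Z\setminus\{0\}\}.$$
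It is finite by (A3), and linearly ordered from $y$ to $z$ by Lemma 2. If $v$ lies between $y$ and $z$, Lemma 2 also gives
$$F(y,z)\setminus\{v\}=F(y,v)\sqcup F(v,z).\tag{1}$$

**Lemma 3.** *If $x\ne y$ lie in the same $N$-orbit, then $F(x,y)\neq\emptyset$.*

*Proof.* Suppose $F(x,y)=\emptyset$. Choose $g=g_k\cdots g_1$ with $gx=y$, where $g_i$ is a rotation about $v_i$ and $k$ is minimal. Put $x_0=x$ and $x_i=g_ix_{i-1}$. By minimality the $x_i$ are distinct. Hence $v_i\in F(x_{i-1},x_i)$ by (A1), and so $k\ge2$.

*A graph in a polygon.* Take a polygon $\Pi$ with vertices labelled $x_0,\dots,x_k$, and cut it by diagonals into $k-1$ triangles. On each side or diagonal $x_ix_j$, mark one point for each element of $F(x_i,x_j)$, in order. Label each mark by its cusp.

Consider one triangle and the tripod spanned by its three labels. A cusp in the interior of a leg has the same angle for the two sides containing that leg. So it is marked on both of these sides or on neither. If it is marked, join the two marks by a chord. These chords are nested around the corners and can be drawn disjointly.

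Every remaining mark of the triangle is labelled by the centre of the tripod. Join these marks to one *central point* of the triangle, avoiding the chords.

*Folding.* By (1), the marks on the side $x_{i-1}x_i$ are, in order,
$$F(x_{i-1},v_i),\qquad v_i,\qquad F(v_i,x_i)=g_iF(v_i,x_{i-1}).$$
Fold this side at the mark $v_i$, so that the mark $u$ on the first half is glued to the mark $g_iu$ on the second. Doing so for $i=1,\dots,k$ gives a disc $Q$ with $k$ interior crease points $p_1,\dots,p_k$.

The side $x_0x_k$ has no marks. So our arcs form a finite graph embedded in the interior of $Q$. Each $p_i$ has valence one, and every other mark has valence two.

Follow the graph from $p_i$ until it reaches another $p_j$ or a central point. There are $k$ starting points and at most $k-1$ central points. So either one path joins two crease points, or two paths end at the same central point. In both cases the graph contains an embedded arc $\sigma$ from $p_i$ to $p_j$, for some $i\ne j$.

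*Reduction.* Start with $\Pi\times\mathcal C$, and glue over the two halves of each folded side by the corresponding $g_i$. This gives a flat bundle with structure group $G$ over $\operatorname{int}Q\setminus\{p_1,\dots,p_k\}$. Its monodromy around $p_i$ is $g_i^{\pm1}$, and around a boundary-parallel loop it is $g^{\pm1}$.

The labels form a parallel section along the interior of $\sigma$. So the monodromies around the two ends of $\sigma$, transported to one point of $\sigma$, are rotations about the same cusp. Hence the monodromy around $\sigma$ is a rotation.

The boundary loop is a product of conjugates of loops around $\sigma$ and around the other $k-2$ crease points. Thus $g$ is a product of $k-1$ rotations, contradicting minimality. ∎

Let $V=N\backslash\mathcal C$, a transitive $\Gamma$-set. Fix a cusp $x$, with image $\bar x\in V$.

**Step 1.** *If $\beta\in P\setminus\mathbb Z\alpha$, then $\beta_x$ acts non-trivially on $V$.*

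Choose $y\ne x$ with $|F(x,y)|$ minimal. By (1), $F(x,y)=\emptyset$. Suppose $\beta_x$ acts trivially on $V$. After adding a multiple of $\alpha$ to $\beta$, we may assume $|c(\beta)|<\kappa$.

No cusp $z$ lies both between $x$ and $y$ and between $x$ and $\beta_xy$. Otherwise $z$ and $\beta_x^{-1}z$ would be distinct cusps between $x$ and $y$, in the same $N$-orbit. Lemma 3 and (1) would then give a point of $F(x,y)$.

So for $v\ne x,y,\beta_xy$, at most one summand in
$$\theta_v(y,\beta_xy)=\theta_v(y,x)+\theta_v(x,\beta_xy)$$
is non-zero. Neither summand lies in $\kappa\mathbb Z\setminus\{0\}$, and neither does $\theta_x(y,\beta_xy)=c(\beta)$. Thus $F(y,\beta_xy)=\emptyset$. But $y$ and $\beta_xy$ are distinct and lie in one $N$-orbit, contradicting Lemma 3.

In particular $N\cap P_x=\langle\alpha_x\rangle$. So $\Gamma$ contains $P/\mathbb Z\alpha\cong\mathbb Z$ and is infinite.

**Step 2.** *If $c(\beta)\notin\kappa\mathbb Z$, then $\bar x$ is the only point of $V$ fixed by $\beta_x$.*

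For $v=\nu x$ with $\nu\in N$, define $h_v:\mathcal C\to\mathbb R/\kappa\mathbb Z$ by $h_v(v)=0$ and $h_v(w)=f_x(\nu^{-1}w)$ for $w\neq v$. This is independent of $\nu$, since $N\cap P_x=\langle\alpha_x\rangle$. Put
$$\omega(w,w')=\sum_{v\in Nx}\big(h_v(w')-h_v(w)\big).$$
A term vanishes unless $v$ equals $w$ or $w'$ or lies between them. By Lemma 3 and (1), any two points of $Nx$ between $w$ and $w'$ are separated by a point of the finite set $F(w,w')$. So the sum is finite.

The function $\omega$ is $N$-invariant, and $\omega(w,w'')=\omega(w,w')+\omega(w',w'')$. For a rotation $\rho$ about a cusp $u$,
$$\omega(w,\rho w)=\omega(w,u)+\omega(\rho u,\rho w)=0.$$
Hence $\omega(x,w)$ depends only on the orbit $Nw$.

By (A1), $h_{\beta_xv}(\beta_xw)-h_v(w)$ equals $c(\beta)$ if $w\ne v$, and $0$ if $w=v$. Let $w\notin Nx$, and reindex the sum for $\omega(x,\beta_xw)$ by $v\mapsto\beta_xv$. Only the term $v=x$ differs from the corresponding term of $\omega(x,w)$, and we get
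$$\omega(x,\beta_xw)=\omega(x,w)+c(\beta).$$
So $\beta_xw\notin Nw$, which proves Step 2.

Since $c(P)\ne\kappa\mathbb Z$, some $\beta$ satisfies the hypothesis of Step 2. A central element $h\in\Gamma$ commutes with the image of $\beta_x$, so it fixes $\bar x$. Therefore $h$ lies in the image of $P_x$. Being central, it fixes all of $V$. By Step 1, $h=1$. This proves Theorem C, given Proposition 1. ∎

## 4. Proof of Proposition 1

### 4.1 Fibered knots

Here the monodromy is pseudo-Anosov. Give the punctured fibre its singular flat metric, and let $\Sigma$ be the metric completion of its universal cover. This is a CAT(0) space whose added points are the cusps. The group $G$ acts on it preserving the stable foliation.

The stable prongs at a cusp $x$ are geodesic rays, and consecutive prongs meet at angle $\pi$. No stable leaf joins two singular points or cusps, so prongs at different cusps are disjoint. The prongs at $x$ cut $\Sigma$ into sectors indexed by $\mathbb Z$, and $\lambda_x$ shifts the index by some $j\ge1$. Let $f_x(y)$ be the index of the sector containing $y$, divided by $j$. Then (A1) holds for a homomorphism $c$ with $c(\lambda)=1$ and $\varepsilon\ge1/j$.

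The complement of the sector at $x$ containing $y$ is connected, contains $x$, and misses the prongs at $y$. So it lies in the sector at $y$ containing $x$. This gives (A2).

The geodesic from $y$ to $z$ contains finitely many cusps. For any other cusp $x$ it meets at most one prong at $x$, because two such prongs form a geodesic through $x$. Then $|\theta_x(y,z)|\le1/j$, which gives (A3).

### 4.2 The foliation

From now on $K$ is not fibered. Let $S$ be a minimal genus Seifert surface. We use two theorems.

* **Gabai** [Ga1, Theorem 3.1 and Corollary 8.2]. The surface $S$ is a leaf of a co-oriented taut finite depth foliation of $X$, which meets $\partial X$ transversely in a foliation by longitudes.
* **Fenley** [Fe]. The surface $S$ is quasi-Fuchsian, and in particular geometrically finite.

Every leaf meets $\partial X$. Otherwise, by finite depth, the closed set of leaves missing $\partial X$ would contain a closed surface. That surface separates $S^3$, contradicting tautness.

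From here on, "leaf" means a leaf in $\tilde X$ unless stated otherwise. We use the standard consequences of Novikov's theorem (see [Ca]). Leaves are simply connected and separate $\tilde X$, and a transversal meets each leaf at most once. The leaf space $\mathcal L$ is a simply connected oriented 1-manifold, possibly non-Hausdorff.

Write $\ell\le\ell'$ if there is an upward transversal from $\ell$ to $\ell'$. The leaves between them then form a compact interval $[\ell,\ell']$. Two transversals that overlap and then part do so at a *non-separated pair*: two distinct leaves that are limits of the same one-sided family of leaves. Let $H(\ell)$ be the closed upper side of $\ell$ in $\mathcal L$.

The leaves meeting a cusp $x$ form an open line $L_x\subset\mathcal L$. The element $\mu_x$ translates this line. Because the boundary foliation consists of longitudes, $\lambda_x$ *fixes it pointwise*. Each end of $L_x$ crosses infinitely many lifts of $S$, so neither end is contained in a compact interval.

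Let $\mathcal C_\ell=\{x:\ell\in L_x\}$. This is the set of boundary lines of the oriented simply connected surface $\ell$, so it is circularly ordered.

It has at least two elements. Otherwise the image of $\ell$ in $X$ would have one boundary circle and infinite cyclic fundamental group, so it would be non-compact. But a non-compact leaf of $X$ accumulates on some leaf. That leaf meets $\partial X$, so the non-compact leaf has infinitely many boundary circles.

For $o\in\mathcal C_\ell$, let $<_o$ be the linear order on $\mathcal C_\ell\setminus\{o\}$ obtained by going round from $o$. Choose orientations so that $\lambda_o$ is increasing. Its orbits are unbounded in both directions, since high powers of $\lambda_o$ move a compact arc issuing from $o$ past any other such arc.

We need three further facts.

**(F1)** *The circular order of three cusps is the same on all leaves meeting all three.*

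Those leaves form an interval, and compact arcs lift to nearby leaves.

**(F2)** *If $m,m'$ are non-separated, then $\mathcal C_m\cap\mathcal C_{m'}=\emptyset$. In the leaves approaching $m$ and $m'$, no pair from $\mathcal C_m$ links a pair from $\mathcal C_{m'}$.*

No transversal meets both leaves. Compact arcs in $m$ and in $m'$ are disjoint, so they lift to disjoint arcs in nearby leaves.

**(F3)** *If $x\ne y$, then sufficiently high leaves of $L_x$ and $L_y$ are incomparable.*

If a lift of $S$ lies in $L_x\cap L_y$, its stabilizer contains $\lambda_x$ and $\lambda_y$. Its convex hull in $\mathbb H^3$ then contains the geodesic joining their fixed points. Only finitely many of these hulls contain a given point, because the unit neighbourhood of the convex core of $\mathbb H^3/\pi_1S$ has finite volume. So $L_x$ and $L_y$ define directed lines in the Bass–Serre tree of $S$ with distinct forward ends. This gives (F3).

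### 4.3 Transport of cuts

A *cut* of $\ell$ is a linear order on $\mathcal C_\ell$ inducing its circular order. For $o\in\mathcal C_\ell$, the *$o$-code* of a cut is the set of cusps that come after $o$. This identifies cuts with initial segments of $(\mathcal C_\ell\setminus\{o\},<_o)$, including the empty and full segments.

Let $\zeta_y$ be the cut in which $y$ comes last. Its $o$-code is $A_y=\{w: w\le_oy\}$ if $y\ne o$, and is empty if $y=o$.

Let $\ell\le\ell'$ lie in $L_o$. A *chain* consists of leaves $\ell=\ell_0\le\dots\le\ell_{r+1}=\ell'$ and cusps $w_0,\dots,w_r\ne o$ such that
$$[\ell_i,\ell_{i+1}]\subset L_{w_i}\quad(0\le i\le r),\qquad w_i\le_ow_{i-1}\ \text{ in }\ell_i\quad(1\le i\le r).$$
For an initial segment $A$ at $\ell$, let $\tau A=\tau_{\ell\ell'}A$ be the set of final cusps $w_r$ of chains with $w_0\in A$. It is an initial segment at $\ell'$.

**(T1)** *We have $\tau_{\ell'\ell''}\tau_{\ell\ell'}=\tau_{\ell\ell''}$, and $\tau$ commutes with unions and with $\lambda_o$.*

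This is immediate from the definition.

**(T2)** *If $w\neq o$ and $[\ell,\ell']\subset L_w$, then $w\in\tau A$ if and only if $w\in A$.*

The constant chain gives one direction. For the other, (F1) shows that a chain starting strictly before $w$ stays strictly before $w$.

**(T3)** *If $A$ is non-empty and proper, so is $\tau A$.*

Cover $[\ell,\ell']$ by successive lines $L_{w_0},\dots,L_{w_r}$ with $w_i\ne o$. Applying a power of $\lambda_o$ to $w_i$ does not change $L_{w_i}\cap L_o$. So we can make the $w_i$ decrease with $w_0\in A$, which shows $\tau A\ne\emptyset$. We can also make them increase with $w_0\notin A$. Then (T1) and (T2) give $w_r\notin\tau A$.

*As a map on cuts, $\tau$ does not depend on $o$.* Suppose $[\ell,\ell']\subset L_o\cap L_{o'}$. By symmetry, assume $o'$ precedes $o$ in the given cut. Let $A$ be its $o$-code. Its $o'$-code is then $J\cup A$, where $J=\{w: w\le_{o'}o\}$ on each leaf.

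The $o'$-chains from $J\cup A$ reach all of $J$ at $\ell'$, by following $o$. A chain that enters $J$ stays in $J$. The remaining chains stay in the arc from $o$ to $o'$, and are exactly the $o$-chains from $A$. So the transported $o'$-code is $J\cup\tau A$, as required.

By subdividing intervals, we now get a $G$-equivariant transport of cuts for all $\ell\le\ell'$, compatible with composition. By (T2), it preserves the relative order of any two cusps whose lines contain $[\ell,\ell']$. Along $L_y$ it carries $\zeta_y$ to $\zeta_y$.

### 4.4 Values of cuts

Fix a cusp $x$, and let $P$ act through $P_x$. Call a cut of a leaf of $L_x$ *bounded* if its $x$-code is non-empty and proper. Let $\mathcal D$ be the direct limit of the sets of bounded cuts under transport up $L_x$.

Inclusion of $x$-codes orders $\mathcal D$ linearly, and $P$ preserves this order. The element $\lambda_x$ is strictly increasing, with orbits unbounded in both directions.

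Fix $d_0\in\mathcal D$, and consider Poincaré's translation number
$$c(\beta)=\lim_{j\to\infty}\tfrac1j\max\{k:\lambda_x^kd_0\le\beta_x^jd_0\}.$$
It is a homomorphism because $P$ is abelian. We have $c(\lambda)=1$, and $\beta_xd_0\le\beta'_xd_0$ implies $c(\beta)\le c(\beta')$. So
$$\phi(d)=\sup\{c(\beta):\beta_xd_0\le d\}$$
is finite and non-decreasing, and $\phi(\beta_xd)=\phi(d)+c(\beta)$. We call $\phi$ the *value* of a bounded cut.

**Lemma 4.** *Let $A$ be the $x$-code of a bounded cut of $\ell\in L_x$. With $y$ ranging over $\mathcal C_\ell\setminus\{x\}$, put*
$$s=\sup_{y\in A}\phi(\zeta_y),\qquad s'=\inf_{y\notin A}\phi(\zeta_y).$$
*Then $s'-s\le\varepsilon$. Consequently every open interval of length greater than $\varepsilon$ contains some $\phi(\zeta_y)$.*

*Proof.* Suppose $s'-s>\varepsilon$. Choose $\beta$ with $0<c(\beta)<s'-s$ and $\beta_x\ell\le\ell$. If $c$ has a kernel, the second condition is arranged by adding an element of the kernel. If $c$ is injective, it is arranged using the density of the multiples of $c(\mu)$ of either sign in $\mathbb R/\mathbb Z$.

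Every bounded cut of $\ell$ other than $A$ has value at most $s$ or at least $s'$. Let $y\in A$ satisfy $\phi(\zeta_y)>s-c(\beta)$. Transport $\beta_xA_y$ from $\beta_x\ell$ to $\ell$. Its value lies in $(s,s')$, so $\tau(\beta_xA_y)=A$.

These sets $A_y$ have union $A$. So (T1) gives $\tau(\beta_xA)=A$, which forces $c(\beta)=0$, a contradiction. ∎

Let
$$D_x=\{\ell\in\mathcal L:\ \ell\le a\text{ for some }a\in L_x\}.$$
This set is open, connected and downward closed.

**Lemma 5.** *Let $\ell\in D_x\setminus L_x$. Every cut of $\ell$ is transported to a bounded cut on $L_x$. The resulting values lie in a closed interval of length at most $\varepsilon$.*

*Proof.* Take $a\in L_x$ above $\ell$. Going down, $[\ell,a]$ and $L_x$ part at a non-separated pair $m\in[\ell,a]$, $m'\in L_x$. It suffices to treat cuts of $m$.

Choose $o\in\mathcal C_m$. The set $B=\{u\in\mathcal C_{m'}\setminus\{x\}:u<_xo\}$, evaluated in nearby leaves, is an initial segment. It is non-empty and proper because $\lambda_x$-orbits are unbounded. Take $u\in B$ and $u'\in\mathcal C_{m'}\setminus(B\cup\{x\})$, so that $u'<_ox<_ou$. Choose $t\in(m,a]$ with $(m,t]\subset L_o\cap L_u\cap L_{u'}$.

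Let $A$ be the $o$-code of a cut of $m$. Suppose $u'\in\tau_{mt}A$. Then $u'\in\tau_{mt}A_w$ for some $w\in A$. By (T2), $u'<_ow$ in leaves close to $m$. By (F2), also $u<_ow$. Hence $u\in\tau_{mt}A$.

So $\tau_{mt}A$ contains all or none of $u',x,u$. In either case these cusps occur in the order $u',x,u$ in the transported cut. Its $x$-code therefore contains $u$ and not $u'$. So the cut is bounded, with value between $\phi(\zeta_u)$ and $\phi(\zeta_{u'})$. Since $u$ and $u'$ were arbitrary, Lemma 4 applied to $B$ finishes the proof. ∎

### 4.5 The functions $f_x$

Let $y\ne x$. If $L_y$ meets $D_x$, let $f_x(y)$ be the value of $\zeta_y$ after transport from a leaf of $L_y\cap D_x$ up to $L_x$. The choice of leaf does not matter, since transport along $L_y$ preserves $\zeta_y$.

Now let $b$ be a leaf in the frontier of $D_x$. The leaves just below $b$ lie in $D_x$, so $D_x$ lies on the lower side of $b$. Follow a transversal from one of these leaves up to $L_x$ and then along $L_x$. It passes through a leaf $m\in D_x$ non-separated from $b$.

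For $y\in\mathcal C_b$, (T2) shows that the transport of $\zeta_y$ to $m$ is the order $<_y$ on $\mathcal C_m$. By (F2) this order does not depend on $y\in\mathcal C_b$. So $f_x$ is constant on $\mathcal C_b$.

A path leaves $D_x$ through a frontier leaf $b$, and can leave $H(b)$ only by re-entering $D_x$. So $\mathcal L\setminus D_x$ is the disjoint union of the sets $H(b)$. If $L_y$ meets $H(b)$, define $f_x(y)$ to be the constant value of $f_x$ on $\mathcal C_b$. This agrees with the first definition, since a line meeting both $D_x$ and $H(b)$ contains $b$. We obtain:

**(E)** *If a path in $\mathcal L$ from $L_y$ to $L_z$ avoids $D_x$, then $f_x(y)=f_x(z)$.*

By construction $f_x(\beta_xy)=f_x(y)+c(\beta)$. So setting $f_{gx}(gy)=f_x(y)$ defines the functions at all cusps, up to additive constants, and (A1) holds.

### 4.6 Proof of (A2)

Let $x,y,z$ be distinct. We first reduce to the case where $L_z$ meets $D_x\cup D_y$. If it does not, follow a path from $L_z$ until it first reaches a leaf $b$ in the closure of this open set. Replace $z$ by a cusp of $\mathcal C_b$. Its line meets $D_x\cup D_y$, and by (E) neither $f_x(z)$ nor $f_y(z)$ changes.

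If $L_z$ contains a leaf of $D_y\setminus D_x$, the transversal from that leaf up to $L_y$ avoids $D_x$. Then $f_x(z)=f_x(y)$ by (E). The case of $D_x\setminus D_y$ is symmetric.

So let $\ell\in L_z\cap D_x\cap D_y$. By (F3), the transversals from $\ell$ to high leaves of $L_x$ and $L_y$ part at a non-separated pair $m\in D_x$, $m'\in D_y$. The leaves of $D_x$ above $\ell$ are linearly ordered, so $m'\notin D_x$. Likewise $m\notin D_y$.

Let $\xi$ be the cut of $m$ given by $<_{w'}$, for any $w'\in\mathcal C_{m'}$. Let $\xi'$ be the cut of $m'$ given by $<_w$, for any $w\in\mathcal C_m$. By §4.5, $f_x(y)$ is the value of $\xi$ at $x$, and $f_y(x)$ is the value of $\xi'$ at $y$.

Transport $\zeta_z$ up from $\ell$. By (T2) it determines a linear order $\prec$ on $\mathcal C_m\cup\mathcal C_{m'}$, compatible with the circular order. Its restrictions are the transported cuts of $m$ and of $m'$. There are two cases.

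* Suppose $w_1\prec w'\prec w_2$ for some $w_1,w_2\in\mathcal C_m$ and $w'\in\mathcal C_{m'}$. By (F2), all of $\mathcal C_{m'}$ lies between $w_1$ and $w_2$ in $\prec$. So $\prec$ restricts to $\xi'$, and $f_y(z)=f_y(x)$.
* Otherwise each $w'\in\mathcal C_{m'}$ precedes or follows all of $\mathcal C_m$. So $\prec$ restricts to $\xi$, and $f_x(z)=f_x(y)$.

This proves (A2).

### 4.7 Proof of (A3)

Fix $\eta>\varepsilon$. First suppose $y,z\in\mathcal C_\ell$, and join them by a compact arc $\gamma\subset\ell$. If $\ell\notin D_x$, then $\theta_x(y,z)=0$ by (E). If $\ell\in D_x\setminus L_x$, then $|\theta_x(y,z)|\le\varepsilon$ by Lemma 5. It remains to treat the cusps $x\in\mathcal C_\ell$.

Fix a cusp $o$ and a leaf $t\in L_o$. By Lemma 4 and compactness of $\mathbb R/\mathbb Z$, there are finitely many $\lambda_o$-orbits in $\mathcal C_t\setminus\{o\}$ whose $f_o$-values meet every open interval of length $\eta$. Join $o$ to representatives of these orbits by compact arcs in $t$, and lift the arcs to nearby leaves.

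Since $L_o/P_o$ is compact, we obtain a compact set $Z\subset\tilde X$ with the following property. For every $t\in L_o$, every open interval of length $\eta$ contains $f_o(u)$ for some cusp $u$ joined to $o$ by an arc in $t\cap P_oZ$.

Suppose $x=go\in\mathcal C_\ell$ and $|\theta_x(y,z)|\ge\eta$. Then some cusp $u$, with $f_x(u)$ strictly between $f_x(y)$ and $f_x(z)$, is joined to $x$ by an arc in $\ell\cap gP_oZ$. Since $f_x$ is monotone for $<_x$, the pairs $\{x,u\}$ and $\{y,z\}$ are linked. So $\gamma$ meets $gP_oZ$. Only finitely many elements of $G$ move $Z$ to meet $\gamma$, so there are only finitely many such $x$.

Finally, suppose (A3) holds for $(y,w)$ and for $(w,z)$. By the remark after Lemma 2, for all but finitely many $x$ the angle $\theta_x(y,z)$ equals $0$, $\theta_x(y,w)$ or $\theta_x(w,z)$. So (A3) holds for $(y,z)$. The lines $L_y$ form an open cover of the connected space $\mathcal L$, so any two cusps are joined by a finite sequence in which consecutive cusps share a leaf. Thus (A3) holds for all pairs, and Proposition 1 is proved. ∎

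## 5. Proofs of the surgery results

**Proof of Theorem B.** Let $Y=S^3_{p/q}(K)$ be Seifert fibered, with $|q|\ge2$. If the base were non-orientable, $Y$ would contain a vertical Klein bottle. Gordon and Luecke [GL2] proved that a surgery on a hyperbolic knot containing a Klein bottle is integral. So the base is orientable.

Then either $\pi_1Y$ is finite, or the regular fibre is a non-trivial central element. By Theorem C, $c(p\mu+q\lambda)$ is zero or generates $c(P)$. The same holds for $c(\mu)$, since $X(\mu)=S^3$.

If $c(\mu)=0$, then $c(P)=\mathbb Z$ and $c(p\mu+q\lambda)=q$. This contradicts $|q|\ge2$. So in this case there is no such slope, and any $n\neq 0$ will do.

Otherwise $c(\mu)$ generates a group containing $c(\lambda)=1$. So $c(\mu)=-1/n$ for a non-zero integer $n$, which does not depend on $p/q$. Now $c(p\mu+q\lambda)=(nq-p)/n$, and hence $|nq-p|\le1$. Since $p/q$ is not an integer, $|nq-p|=1$. ∎

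**Proof of Theorem A.** Write $r=p/q$ with $0<|p|<q$. Torus knots have Seifert fibered $r$-surgeries by Moser [Mo]. A slope $n\pm1/q$ with $n\ne0$ and $q\geq2$ has absolute value $1/2$ or at least $2/3$. So Theorem B excludes hyperbolic knots.

It remains to exclude satellite knots, which we do for all $0<|r|<1$. By Miyazaki and Motegi [MM], a satellite knot with a non-integral Seifert fibered surgery is a cable knot. So let $K$ be the $(a,b)$-cable of a non-trivial knot $J$, with winding number $a\ge2$.

Then $S^3_r(K)$ is the union of the exterior $E(J)$ and a Seifert manifold over the disc with multiplicities $a$ and $|abq-p|\ge3$. The latter has incompressible boundary and a unique fibration, whose fibre has slope $b/a$ on $\partial E(J)$.

If $S^3_r(K)$ were Seifert fibered, the incompressible torus $\partial E(J)$ would be isotopic to a horizontal or vertical one. It cannot be horizontal, since $E(J)$ is not an $I$-bundle. If it is vertical, then $E(J)$ is Seifert fibered with fibre slope $b/a$. But then $J$ is a torus knot, whose fibre slope is an integer. This is a contradiction. ∎

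**Proof of the Corollary.** (1) The denominator of $r$ is at least 3. By Gordon and Luecke [GL1, GL2], such a surgery on a hyperbolic knot is irreducible and contains no essential torus. It is not Seifert fibered by Theorem A, so it is hyperbolic by geometrization.

(2) Suppose $S^3_r(K)\cong S^3_r(T(a,b))$. This manifold fibres over $S^2$ with three exceptional fibres, of multiplicities $|a|$, $|b|$ and $|abq-p|$ [Mo]. So $K$ is non-trivial, and by Theorem A it is a torus knot. The multiplicities are invariants of the manifold, and $|abq-p|$ is the largest. They therefore determine $\{|a|,|b|\}$. Since $p\neq0$, they also determine the sign of $ab$. Hence $K=T(a,b)$. ∎
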